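\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hE}{\hat{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\divA}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Alexandrov Theorem for complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that geodesic spheres are the only closed, connected and embedded hypersurfaces of constant mean curvature in the complex hyperbolic space $\CH^n$ for every $n\geq 3$. The proof rests on a sharp inequality of Heintze--Karcher type, which holds for all smooth bounded domains.
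\end{abstract}

\maketitle

\section{Introduction}

The geodesic spheres of a rank-one symmetric space are homogeneous, and so they have constant mean curvature (CMC). It is natural to ask whether a space of noncompact type contains any other closed and embedded CMC hypersurface.

For Euclidean and real hyperbolic space the answer is no, by the reflection argument of A.~D.~Aleksandrov \cite{Aleksandrov} from 1956. In 1977 R.~Reilly \cite{Reilly} found a proof in Euclidean space which integrates a Bochner formula for the torsion function. A.~Ros \cite{Ros}, and S.~Montiel and A.~Ros \cite{MontielRos}, reduced the theorem to two ingredients: the Minkowski formula and an inequality going back to E.~Heintze and H.~Karcher \cite{HeintzeKarcher}. S.~Brendle \cite{Brendle} carried this scheme over to a class of warped products.

None of these arguments applies directly to the complex hyperbolic space $\CH^n$ with $n\geq2$. This space has no reflections in hypersurfaces, its geodesic spheres are not umbilic, and it has no conformal position field. The problem in $\CH^n$ was taken up by S.~Fornari, K.~Frensel and J.~Ripoll, see \cite{FFR} and its erratum. V.~Miquel \cite{Miquel} treated Hopf hypersurfaces, for which $J\nu$ is a principal direction, under a lower bound on the corresponding principal curvature. X.~Wang \cite[Theorem E]{Wang} removed this bound by means of a K\"ahler version of Reilly's formula, and recorded the general case as an open problem. In a recent preprint D.~Kalaj \cite{Kalaj} obtained the isoperimetric property of geodesic balls, together with a rigidity statement for stable critical domains.

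We solve the problem in all complex dimensions $n\geq3$. No Hopf, stability or convexity condition is needed, and the value of the mean curvature is arbitrary.

\begin{theorem}[Alexandrov Theorem for complex hyperbolic space] \label{Thm:Main} \ \\
Let $n\geq3$, and let $\Sigma$ be a smooth, closed, connected and embedded hypersurface in $\CH^n$ with constant mean curvature. Then $\Sigma$ is a geodesic sphere.
\end{theorem}

The case $n=2$ is not covered here. Our identities hold in that dimension too, but the estimates of Appendix~\ref{App:Positivity} require $n\geq3$.

The proof has a simple Euclidean model. Let $u$ solve $\Delta u=m$ in $\Omega\subset\R^m$ with $u=0$ on $\Sigma=\partial\Omega$. The vector field $W=x-Du$ is divergence free. The square root of Weinberger's function $|Du|^2-2u$ from \cite{Weinberger} is subharmonic, compare \cite[Theorem 8]{Torsion}. Integrating its Laplacian and using the Minkowski formula one finds
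\[
 \int_\Sigma H\ip{W}{\nu}=(m-1)|\Sigma|-\int_\Sigma H|Du|\geq0 .
\]
If $H\geq H_0>0$, this gives the Heintze--Karcher bound $mH_0|\Omega|\leq(m-1)|\Sigma|$. If $H$ is constant, then equality holds, because $W$ has no flux through $\Sigma$.

In $\CH^n$ we replace the torsion function by the solution of a quasilinear Dirichlet problem built from Busemann functions (Proposition~\ref{Prop:Dirichlet}), and we prove the same inequality for the resulting vector field (Theorem~\ref{Thm:HK}). Since spheres are not umbilic, a Bochner computation leaves terms which are linear in the deviation from a sphere, and these have no sign. We cancel them with an anisotropic coefficient tensor and a vector field tangent to the level sets (Proposition~\ref{Prop:Identity}). The idea of correcting a divergence identity by terms involving the complex structure goes back to D.~Jerison and J.~M.~Lee \cite{JerisonLee}. What remains is a quadratic form, which is positive definite for $n\geq3$ (Proposition~\ref{Prop:Positivity}).

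Section 2 fixes the notation. Section 3 contains the pointwise computations, and Section 4 the proofs of the inequality and of Theorem~\ref{Thm:Main}. The Dirichlet problem is solved in Appendix~\ref{App:Dirichlet}, and the quadratic form is estimated in Appendix~\ref{App:Positivity}.

\section{Preliminaries}

We normalize $\CH^n$ to have holomorphic sectional curvature $-4$. Its metric, connection and complex structure are $\ip{\cdot}{\cdot}$, $D$ and $J$. Complex numbers act on tangent vectors by $iX=JX$. The Hermitian product $(X,Y)=\ip XY+i\ip{X}{JY}$ is complex linear in $X$, and the curvature tensor is
\[
 R(X,Y)Z=-(Z,Y)X+(Z,X)Y-2\ip{X}{JY}JZ .
\]
We identify vectors with one-forms, and symmetric two-tensors with endomorphisms. The mean curvature $H$ of the boundary of a domain is the trace of $D\nu$, where $\nu$ is the outward unit normal.

Let $u\leq0$ be a smooth function with $|Du|<1$, and with $Du\neq0$ wherever $u=0$. We put
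\begin{gather*}
 p=Du,\qquad r=|p|,\qquad w=r^2,\qquad z=\sqrt{1-w},\\
 v=e^{2u},\qquad t=1-v,\qquad \tau=\sqrt{1-vz^2}=\sqrt{t+vw},\qquad \theta=t/\tau^2 .
\end{gather*}
Then $\tau>0$ and $t\leq\theta\leq1$. With $P=p\otimes p$ and $P'=Jp\otimes Jp$ we define
\[
 E=D^2u-I+P-P',\qquad \hE=-z^{-2}E .
\]
Equivalently,
\begin{equation}\label{eq:Dp}
 D_Xp=X-(p,X)p+EX .
\end{equation}
The model functions $u=\log\cosh\dist(\cdot,o)-\log\cosh R$ satisfy $E=0$ and $\tau=\tanh R$. Likewise, the gradient $\beta$ of a Busemann function is a unit vector field with $D_X\beta=X-(\beta,X)\beta$.

Differentiating \eqref{eq:Dp} and inserting the curvature tensor gives the Codazzi equation
\begin{equation}\label{eq:Codazzi}
 (D_XE)Y-(D_YE)X=(p,Y)EX-(p,X)EY+\big(E(X,JY)-E(Y,JX)\big)Jp .
\end{equation}
For a function $\phi$ of $u$ and $w$, equation \eqref{eq:Dp} gives
\begin{equation}\label{eq:dot}
 d\phi=\dot\phi\,du+2\phi_w\,E(p,\cdot),\qquad\text{where}\quad\dot\phi=\phi_u+2z^2\phi_w .
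\end{equation}
In particular $\dot v=2v$, $\dot w=2z^2$ and $\dot\tau=0$.

At a point with $p\neq0$ we use an orthonormal basis with $e_1=p/r$ and $e_{2k}=Je_{2k-1}$. The symbol $\perp$ denotes projection to the span of $e_3,\dots,e_{2n}$, and $\tr^\perp$ is the trace over this span. For a two-form $\Psi$ we write
\[
 [\Psi]=\sum_{k=2}^n\Psi(e_{2k-1},e_{2k}),\qquad\text{so that}\quad[X\wedge Y]=\ip{JX^\perp}{Y^\perp}.
\]

\section{Geometric observations for complex hyperbolic space}

We fix a Busemann function $f$ with gradient $\beta$, and set
\begin{equation}\label{eq:W}
\begin{gathered}
 \sigma=(p,\beta),\qquad Z=\frac{z^2}{1-\bar\sigma}\,\beta,\qquad V=Z-p,\\
 \Phi=\left(\frac{e^f\,|1-\sigma|}{z}\right)^5,\qquad W=v^{-n}\,\Phi\,V .
\end{gathered}
\end{equation}
Let $\mu=\mu_1+i\mu_2=(V,p)$. Then $Z=(1+\mu)\beta$ and $|V|^2=|\mu|^2+z^2$. We define six real one-forms by
\[
 (\hE\,\cdot\,,Z)=a+ia',\qquad(\hE\,\cdot\,,p)=b+ib',\qquad(\hE\,\cdot\,,V)=c+ic' .
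\]
They satisfy $a=b+c$ and $a'=b'+c'$. We also need the positive definite tensor
\[
 \cA=4V\otimes V+JZ\otimes JZ+P+z^2I
\]
and the quadratic form
\[
 N(X)=\cA(\hE X,\hE X)=4c(X)^2+a'(X)^2+b(X)^2+z^2|\hE X|^2 .
\]

\begin{lemma}[Derivative of the vector field] \label{Lem:DW} \ \\
We have $d\log\Phi=5c$ and
\begin{align}
 d\mu(X)&=(V,X)-\mu\,(p,X)+(1+\mu)\,(2b-a+ia')(X),\label{eq:dmu}\\
 D_XW&=v^{-n}\Phi\,\big(\mu X-(p,X)V-2n\ip pX V+KX\big),\label{eq:DW}
\end{align}
where $KX=5c(X)V+(2b-a+ia')(X)Z+z^2\hE X$. Moreover,
\[
 \ip{KX}{\hE X}=N(X)\qquad\text{and}\qquad\divA W=v^{-n}\Phi\tr(\cA\hE).
\]
\end{lemma}

\begin{proof}
From \eqref{eq:Dp} and the formula for $D\beta$ we obtain
\begin{equation}\label{eq:dsigma}
 d\log z^2=-2\,du+2b,\qquad d\log(1-\sigma)=-(\cdot,\beta)-(p,\cdot)+a+ia' .
\end{equation}
Hence $d\log\Phi=5(a-b)$ and
\[
 D_XZ=(1+\mu)X-(p,X)Z+(2b-a+ia')(X)Z .
\]
Together with \eqref{eq:Dp} this gives \eqref{eq:dmu} and \eqref{eq:DW}. Next, $\ip{KX}{\hE X}$ is the value on $X$ of $5c^2+2ab-a^2+a'^2+z^2|\hE\,\cdot\,|^2$, and $2ab-a^2=b^2-c^2$. In the same way $\tr K=\tr(\cA\hE)$. The first three terms in \eqref{eq:DW} have traces $2n\mu_1$, $0$ and $-2n\mu_1$.
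\end{proof}

Our next lemma allows us to integrate by parts along the level sets of $u$. Consider the smooth tensors
\[
 \Lambda X=wJX-\ip pX Jp+\ip{Jp}{X}p,\qquad \Xi(X,Y)=z^2\ip{J\hE X}{\hE Y}.
\]
Where $p\neq0$ we have $\Lambda X=wJX^\perp$.

\begin{lemma}[Tangential identities] \label{Lem:Tangential} \ \\
At points with $p\neq0$ every one-form $\eta$ satisfies
\begin{equation}\label{eq:divLambda}
 \divA(\Lambda\eta)=(2n-2+\tr^\perp E)\,\eta(Jp)+z^2[b\wedge\eta]+z^2\ip{b'^\perp}{\eta^\perp}-w\,[d\eta].
\end{equation}
Moreover $db=0$, and
\begin{equation}\label{eq:curls}
 [db']=-\tr^\perp E-2\,[\Xi+b\wedge b'],\qquad[dc']=2\,[\Xi+b\wedge b'].
\end{equation}
\end{lemma}

\begin{proof}
Since $\Lambda$ is skew, $\divA(\Lambda\eta)=-\eta\big(\sum_k(D_{e_k}\Lambda)e_k\big)-w[d\eta]$. By \eqref{eq:Dp},
\[
 \sum_k(D_{e_k}\Lambda)e_k=JD_pp+D_{Jp}p-(\Delta u)Jp=-(2n-2+\tr^\perp E)Jp+(JEp+EJp)^\perp .
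\]
As $Ep=-z^2b$ and $EJp=-z^2b'$, this proves \eqref{eq:divLambda}.

The first equation in \eqref{eq:dsigma} shows that $b$ is exact. The second shows that $a'+Jp-J\beta$ is closed, and therefore $[da']=-\tr^\perp E$. For $X=X^\perp$ we use \eqref{eq:Dp} and \eqref{eq:Codazzi} to compute
\[
 d\big(E(Jp,\cdot)\big)(X,JX)=z^2\big(E(X,X)+E(JX,JX)\big)+2z^2\,\Xi(X,JX).
\]
Since $E(Jp,\cdot)=-z^2b'$, this gives the formula for $[db']$. Finally $c'=a'-b'$.
\end{proof}

We now choose the coefficients. Put $\kappa=\frac1{2n-1}$ and $\psi=\frac12z^2(1-v^2)$, and let
\begin{gather*}
 g_0=1+\kappa z^2(t-\psi),\qquad g_1=\frac v{\tau^2}+\kappa\psi+\kappa^2t,\qquad g_2=t+\kappa\psi,\\
 G=\frac v\tau\,(g_0I-g_1P-g_2P'),\qquad \cH=\frac{2n-1}\tau+\tau+\tr(GE).
\end{gather*}
These quantities do not depend on $f$. The tensor $\frac\tau vG$ acts on $e_3,\dots,e_{2n}$ as $g_0$, and on $e_1,e_2$ with the eigenvalues
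\[
 G_1=\theta+\tfrac12\kappa z^2t^2-\kappa^2tw,\qquad G_2=1-tw+\tfrac12\kappa z^2t^2 .
\]
Further, we define
\begin{gather*}
 \alpha=\frac{1+(1+\kappa)t}{n-1},\qquad \vartheta=wc'-\mu_1b',\qquad\Theta=\alpha z^2c'+2\kappa\vartheta-2\kappa^2\mu_2b,\\
 U=\frac{v^{1-n}z^2\Phi}{\tau},\qquad \cY=GEW+U\Lambda\Theta .
\end{gather*}
Both $\cH$ and $\cY$ are smooth, also at the critical points of $u$.

\begin{lemma}[Boundary values] \label{Lem:Boundary} \ \\
On the hypersurface $\{u=0\}$ with normal $\nu=p/r$ we have $\cH=H$ and $\ip{\cY}{\nu}=0$.
\end{lemma}

\begin{proof}
There $v=1$ and $\tau=r$, so $G=r^{-1}(I-\nu\otimes\nu)$. The tangential trace of $E$ equals $rH-(2n-1)-r^2$, and both $G$ and $\Lambda$ take values in the tangent space.
\end{proof}

To state the main identity, we write $\varrho=w+\mu_1$ and $(\hE\,\cdot\,,V^\perp)=q+iq'$. Since $wV^\perp=wV-\mu p$, we have
\begin{equation}\label{eq:relations}
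 \vartheta=wa'-\varrho b'=wq'-\mu_2b,\qquad \mu_2b'=wc-\mu_1b-wq .
\end{equation}

\begin{proposition}[Divergence identity] \label{Prop:Identity} \ \\
At points with $p\neq0$ we have $\ip{W}{D\cH}-\divA\cY=U\,(Q_\parallel+Q_\perp)$, where
\begin{align*}
 Q_\parallel&=G_1N(e_1)+G_2N(e_2)-\chi z^2(c\wedge b')(e_1,e_2)-(\tr^\perp E)\big(\Theta(Jp)+\zeta c(p)\big),\\
 Q_\perp&=g_0\sum_{k\geq3}N(e_k)-\zeta z^2\ip{c^\perp}{b^\perp}-z^2\ip{b'^\perp}{\Theta^\perp}+[\Psi].
\end{align*}
Here
\[
 \zeta=\kappa t\left(2vz^2-2w+\tfrac12\theta z^2+\kappa\right),\qquad
 \chi=t\left(2+\theta+\kappa\big(t+\tfrac12\theta vz^2-\kappa\big)\right),
\]
and
\begin{align*}
 \Psi={}&-3g_2z^2\,c\wedge b'-\theta z^2\,b\wedge\Theta\\
 &+\alpha wz^2\big(2\Xi+(5c+4b)\wedge a'-(5c+2b)\wedge b'\big)\\
 &+2\kappa w\big(2\varrho\,\Xi+(4c+b)\wedge\vartheta+((\varrho-2z^2)b+wq)\wedge a'+z^2(c+b)\wedge b'\big)\\
 &-2\kappa^2w\big(4\mu_2c+(1+\mu_1)a'\big)\wedge b .
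\end{align*}
\end{proposition}

\begin{proof}
In $\divA(GEW)-\ip W{D\cH}$ the derivatives of $E$ occur only in the combination \eqref{eq:Codazzi}. So this expression is the sum of a part which is linear in $E$ and a part which is quadratic in $E$. By Lemma~\ref{Lem:Tangential} the same is true for $\divA(U\Lambda\Theta)$. We show that the linear parts cancel, and then collect the quadratic parts. We abbreviate
\begin{align*}
 L_1&=\mu_1\tr E, & L_2&=\mu_1E(Jp,Jp), & L_3&=\mu_1E(p,p),\\
 L_4&=E(p,V), & L_5&=E(Jp,JV), & L_6&=\mu_2E(p,Jp).
\end{align*}

\emph{Step 1: The linear part of $\divA(GEW)-\ip W{D\cH}$.}
For $T\in\{I,P,P'\}$ let $v^{-n}\Phi\,\ell(T)$ be the linear part of $\divA(TEW)-\ip W{D\tr(TE)}$. In each line below the first bracket comes from \eqref{eq:Codazzi}, the second from \eqref{eq:DW}, and the remaining terms from the derivatives of $T$:
\begin{align*}
 \ell(I)={}&(L_1+L_4+L_5)+(L_1-(2n+1)L_4+L_5),\\
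 \ell(P)={}&(L_3+L_6-wL_4)+(L_3+L_6-(2n+1)wL_4)\\
 &+(2n+z^2)L_4-2(L_4-L_3+L_6),\\
 \ell(P')={}&(L_2-L_6+2wL_4+wL_5)+(L_2-L_6+wL_5)\\
 &-(1+w)L_4-2(L_5-L_2-L_6).
\end{align*}
Thus
\begin{gather*}
 \ell(I)=2L_1-2nL_4+2L_5,\qquad \ell(P)=4L_3+\big(2n-1-(2n+3)w\big)L_4,\\
 \ell(P')=4L_2-z^2L_4-2z^2L_5 .
\end{gather*}
By \eqref{eq:dot}, a coefficient $\phi(u,w)$ in front of $I$, $P$ or $P'$ contributes in addition $\dot\phi\,(L_4-L_1)$, $\dot\phi\,(wL_4-L_3)$ or $-\dot\phi\,L_2$, respectively. Also $d\tau=\frac v\tau E(p,\cdot)$. Hence the linear part is $Uz^{-2}$ times
\begin{align*}
 &-\dot g_0L_1+(\dot g_2-2g_2)L_2+(\dot g_1-2g_1)L_3+2(g_0+z^2g_2)L_5\\
 &+\Big(\dot g_0-(2n-2)g_0-(2n-1)z^2g_1-w(\dot g_1-2g_1)+z^2g_2-1+\frac{2n-1}{\tau^2}\Big)L_4 .
\end{align*}
We have $\dot t-2t=-2$, $\dot\psi-2\psi=-2z^2$ and $\dot g_0=-2\kappa wz^2$. So the last display equals
\begin{equation}\label{eq:L}
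\begin{aligned}
 L={}&2\kappa wz^2L_1-2(1+\kappa z^2)L_2-2\kappa(z^2+\kappa)L_3\\
 &+2\kappa^2wL_4+2\big(1+(1+\kappa)tz^2\big)L_5 .
\end{aligned}
\end{equation}

\emph{Step 2: The linear part of $\divA(U\Lambda\Theta)$.}
We apply \eqref{eq:divLambda} to $\eta=U\Theta$. Up to a multiple of $du$ we have
\begin{equation}\label{eq:dU}
 d\log U=5c+2b+vz^2\tau^{-2}\,b .
\end{equation}
By \eqref{eq:dmu}, the parts of $(d\mu_1)^\perp$ and $(d\mu_2)^\perp$ which do not contain $E$ are $V^\perp$ and $-JV^\perp$. Using \eqref{eq:curls}, we find that the linear part is $U$ times
\[
 (2n-2)\Theta(Jp)+2\kappa w\,b'(JV^\perp)-2\kappa w\mu_1\tr^\perp E+2\kappa^2w\,b(V^\perp).
\]
After multiplication by $-z^2$ this becomes
\begin{align*}
 &(2n-2)\big((\alpha z^2+2\kappa w)L_5-2\kappa L_2-2\kappa^2L_6\big)+2\kappa(wL_5-L_2+L_6)\\
 &\qquad+2\kappa z^2(wL_1-L_2-L_3)+2\kappa^2(wL_4-L_3-L_6).
\end{align*}
Since $(2n-1)\kappa=1$, this agrees with \eqref{eq:L}. The linear part is therefore $-Uz^{-2}L$, and it cancels the one from Step 1.

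\emph{Step 3: The quadratic part of $\divA(GEW)-\ip W{D\cH}$.}
By Lemma~\ref{Lem:DW} the term $K$ in \eqref{eq:DW} contributes
\[
 -U\Big(G_1N(e_1)+G_2N(e_2)+g_0\sum_{k\geq3}N(e_k)\Big).
\]
Let $G_*$ be the differential of $G$ with respect to $p$ at fixed $u$. The other quadratic terms are
\[
 \sum_k\ip{G_*(Ee_k)e_k}{EW}-\tr\big(G_*(EW)E\big)=\frac v\tau\ip{EW}{C}=-U\,c(C),
\]
where
\[
 C=\zeta\,\big(Ep-(\tr E)p\big)+\zeta_*\big(E(Jp,Jp)p-E(p,Jp)Jp\big)-3g_2JEJp
\]
and
\[
 \zeta=\frac{2\tau}v\,\partial_w\Big(\frac{vg_0}\tau\Big)+g_1,\qquad
 \zeta_*=\frac{2\tau}v\,\partial_w\Big(\frac{vg_2}\tau\Big).
\]
We have $\partial_wg_0=\kappa t(vz^2-w)$, $2\partial_wg_2=-\kappa t(1+v)$ and $vw/\tau^2=1-\theta$. These give the stated value of $\zeta$, as well as $3g_2+w\zeta_*-\zeta=\chi$. Separating the span of $e_1,e_2$ from its complement, we obtain
\[
 c(C)=-\chi z^2(c\wedge b')(e_1,e_2)-\zeta(\tr^\perp E)\,c(p)-\zeta z^2\ip{c^\perp}{b^\perp}-3g_2z^2[c\wedge b'].
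\]

\emph{Step 4: The quadratic part of $\divA(U\Lambda\Theta)$.}
We use \eqref{eq:divLambda}, \eqref{eq:dU} and $wvz^2\tau^{-2}-z^2=-\theta z^2$. The quadratic part is then $-U$ times
\[
 -(\tr^\perp E)\Theta(Jp)-z^2\ip{b'^\perp}{\Theta^\perp}-\theta z^2[b\wedge\Theta]+w\,[\alpha z^2\Psi_1+2\kappa\Psi_2-2\kappa^2\Psi_3].
\]
The forms $\Psi_k$ come from the three summands of $\Theta$. By \eqref{eq:dmu}, \eqref{eq:dsigma} and \eqref{eq:curls} they are
\begin{align*}
 \Psi_1&=(5c+4b)\wedge c'+2\Xi+2b\wedge b',\\
 \Psi_2&=(5c+2b)\wedge\vartheta-2z^2b\wedge c'+2\varrho\,(\Xi+b\wedge b')-\big((1+\mu_1)(2b-a)-\mu_2a'\big)\wedge b',\\
 \Psi_3&=\big(5\mu_2c+\mu_2(2b-a)+(1+\mu_1)a'\big)\wedge b .
\end{align*}
Insert $c'=a'-b'$ and $a=b+c$. Then $\Psi_1$ and $\Psi_3$ become the brackets in the second and fourth line of $\Psi$. In $\Psi_2$ the explicit multiples of $b\wedge b'$ cancel, because $1+\mu_1=\varrho+z^2$. Finally, \eqref{eq:relations} gives
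\[
 (\varrho a+\mu_2a')\wedge b'=-a\wedge\vartheta+(\varrho b+wq)\wedge a',
\]
so $\Psi_2$ is the bracket in the third line of $\Psi$.
\end{proof}

The following estimate takes the place of the classical trace inequality for the Hessian. It is proved in Appendix~\ref{App:Positivity}.

\begin{proposition}[Positivity of the quadratic form] \label{Prop:Positivity} \ \\
Let $n\geq3$. At points with $u<0$ and $p\neq0$ we have $Q_\parallel+Q_\perp\geq0$, with equality only if $E=0$.
\end{proposition}

\section{Heintze--Karcher type inequality}

Let $\Omega\subset\CH^n$ be a bounded, connected open set with smooth boundary $\Sigma$. We fix Busemann functions $f_+$ and $f_-$ of two different points at infinity. The quantities of Section 3 built from them carry the index $\pm$. The next result is proved in Appendix~\ref{App:Dirichlet}.

\begin{proposition}[Dirichlet problem] \label{Prop:Dirichlet} \ \\
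There is a function $u\in C^\infty(\overline\Omega)$ with $|Du|<1$ on $\overline\Omega$ such that
\[
 \divA(W_++W_-)=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\Sigma .
\]
It satisfies $u<0$ in $\Omega$ and $\partial_\nu u>0$ on $\Sigma$.
\end{proposition}

\begin{theorem}[Heintze--Karcher type inequality for complex hyperbolic space] \label{Thm:HK} \ \\
Let $n\geq3$, and let $u$ be as in Proposition~\ref{Prop:Dirichlet}. Then
\[
 \int_\Sigma H\,\ip{W_++W_-}{\nu}\geq0,
\]
with equality if and only if $\Omega$ is a geodesic ball.
\end{theorem}

\begin{proof}
Consider the smooth function
\[
 F=\ip{W_++W_-}{D\cH}-\divA(\cY_++\cY_-)=\divA\big(\cH\,(W_++W_-)-\cY_+-\cY_-\big).
\]
By Lemma~\ref{Lem:Boundary} and the divergence theorem,
\[
 \int_\Sigma H\,\ip{W_++W_-}{\nu}=\int_\Omega F .
\]
The set $\{p\neq0\}$ is dense in $\Omega$. Indeed, on an open set with $p=0$ we would have $\hE=I$, and so $\divA(W_++W_-)>0$ by Lemma~\ref{Lem:DW}. On this dense set $F\geq0$ by Propositions~\ref{Prop:Identity} and~\ref{Prop:Positivity}. This proves the inequality.

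If equality holds, then $E=0$ on $\{p\neq0\}$, and hence on $\Omega$. Let $o\in\Omega$ be a minimum point of $u$, and let $R=\dist(o,\Sigma)$. Along a unit speed geodesic $\gamma$ starting at $o$, equation \eqref{eq:Dp} is an ordinary differential equation for $p$ with $p(o)=0$. Its solution is $p=\tanh(s)\,\gamma'(s)$. Thus $u=u(o)+\log\cosh\dist(\cdot,o)$ on the closure of $B_R(o)$. The sphere $\partial B_R(o)$ meets $\Sigma$, so $u$ vanishes on all of it, and it is contained in $\Sigma$. Since $\Omega$ is connected, $\Omega=B_R(o)$.

Conversely, on a geodesic sphere $H$ is constant, and the flux of $W_++W_-$ vanishes.
\end{proof}

\begin{proof}[Proof of Alexandrov's Theorem, Theorem~\ref{Thm:Main}] \ \\
Since $\CH^n$ is diffeomorphic to $\R^{2n}$, the hypersurface $\Sigma$ is the boundary of a bounded, connected open set $\Omega$. Let $u$ be given by Proposition~\ref{Prop:Dirichlet}. As $H$ is constant,
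\[
 \int_\Sigma H\,\ip{W_++W_-}{\nu}=H\int_\Omega\divA(W_++W_-)=0 .
\]
By the equality case of Theorem~\ref{Thm:HK}, $\Omega$ is a geodesic ball.
\end{proof}

\appendix

\section{Solution of the Dirichlet problem}\label{App:Dirichlet}

We prove Proposition~\ref{Prop:Dirichlet} by the continuity method. Regard the quantities in \eqref{eq:W} as functions of $x\in\overline\Omega$ and $p\in T_x\CH^n$, and put
\[
 \lambda_\pm=\frac{e^{5f_\pm}|1-\sigma_\pm|^5}{e^{5f_+}|1-\sigma_+|^5+e^{5f_-}|1-\sigma_-|^5},\qquad
 \cB=\frac{\lambda_+\cA_++\lambda_-\cA_-}{z^2}.
\]
Since $\beta_+\neq\beta_-$ at every point, the denominator of $\lambda_\pm$ is positive on the compact set $\{|p|\leq1\}$. Inserting $V=Z-p$ we see that
\[
 \cB=5z^{-2}P+\cB_0,\qquad\cB\geq I+z^{-2}P,
\]
where $\cB_0$ is $C^1$ on $\{|p|\leq1\}$ and smooth on $\{|p|<1\}$. The function $h=\tr(\cB(I-P+P'))$ has the same regularity as $\cB_0$, and it is positive for $|p|<1$. By Lemma~\ref{Lem:DW} we have to solve
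\begin{equation}\label{eq:PDE}
 \tr\big(\cB(x,Du)\,D^2u\big)=s\,h(x,Du)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\Sigma,
\end{equation}
for $s=1$.

\begin{lemma}[Gradient estimate] \label{Lem:Gradient} \ \\
There is $\varepsilon>0$ such that, for all $s\in[0,1]$, every solution $u\in C^\infty(\overline\Omega)$ of \eqref{eq:PDE} with $\max|Du|<1$ satisfies $z\geq\varepsilon$.
\end{lemma}

\begin{proof}
By the maximum principle and $|Du|<1$ we have $-\operatorname{diam}\Omega\leq u\leq0$. Below, $C$ denotes constants which are independent of $u$, $s$ and the large parameter $M$.

We begin at the boundary. There is $\rho_0>0$ such that every $x_0\in\Sigma$ is touched by an exterior ball $B_{\rho_0}(y)$. On $\overline\Omega$ the function $\rho=\dist(\cdot,y)-\rho_0$ takes values in $[0,\delta]$, where $\delta=\operatorname{diam}\Omega$. Define $\phi$ by $\phi(0)=0$, $\phi'>0$ and $1-\phi'(\rho)^2=\frac34e^{M(\rho-\delta)}$. Then $\phi'\geq\frac12$ on $[0,\delta]$. For $\underline u=-\phi(\rho)$ we have $-\phi''=Mz^2/(2\phi')$ and $\tr(PD^2\rho)=0$. Therefore
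\[
 \tr\big(\cB(x,D\underline u)\,D^2\underline u\big)\geq\tfrac12M\phi'-C>\sup h
\]
if $M$ is large. So $\underline u-u$ has no interior maximum, and $\underline u\leq u\leq0$ with equality at $x_0$. This gives $z^2\geq\frac34e^{-M\delta}$ on $\Sigma$.

Now take a new constant $M\geq2$. Suppose that $-\log z^2+\frac12Mu^2$ has an interior maximum at which $z\leq1/M$. At this point $D\log z^2=Mu\,p$, that is, $D_pp=-\frac12Muz^2p$. In particular the derivatives of $\cB_0(x,Du)$ and $h(x,Du)$ in the direction $p$ are bounded, and $D_p(z^{-2}P)=-Muz^{-2}P$. Differentiating \eqref{eq:PDE} yields
\[
 \tr(\cB\,D_pD^2u)\geq-\tfrac52M^2u^2w-C|D^2u|-C .
\]
The Ricci identity gives
\[
 -\tfrac12z^2D^2\log z^2=D_pD^2u+(D^2u)^2+R(\cdot,p)p+\tfrac12M^2u^2z^2P .
\]
The curvature term annihilates $p$, so its trace against $\cB$ is bounded. Since $M^2z^2\leq1$, we obtain
\[
 -\tfrac12z^2\tr(\cB\,D^2\log z^2)\geq|D^2u|^2-C|D^2u|-C-\tfrac52M^2u^2wz^2\geq-C .
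\]
On the other hand $w\geq\frac34$, and
\[
 \tfrac14Mz^2\tr\big(\cB\,D^2(u^2)\big)=\tfrac12Mz^2\big(\cB(p,p)+suh\big)\geq\tfrac12Mw^2-C .
\]
For large $M$ the sum of the two left-hand sides is positive, which is impossible at a maximum. So the maximum lies on $\Sigma$ or at a point with $z>1/M$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Dirichlet}]
Consider the set of all $s\in[0,1]$ for which \eqref{eq:PDE} has a smooth solution with $\max|Du|<1$. It contains $s=0$, where $u=0$. The linearized operator is elliptic and has no term of order zero, so the set is open by the implicit function theorem.

By Lemma~\ref{Lem:Gradient} the gradients of all solutions stay in a compact set on which the equation is uniformly elliptic with smooth coefficients. For such quasilinear equations a $C^1$ bound implies a global $C^{1,\gamma}$ bound for some $\gamma>0$; this is \cite[Theorem 13.7]{GT}, applied in the coordinates of the ball model. Schauder estimates then bound all derivatives, and so the set is closed. Hence it contains $s=1$. Since $h>0$, the remaining claims follow from the strong maximum principle and the Hopf lemma.
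\end{proof}

\section{Positivity of the quadratic form}\label{App:Positivity}

We prove Proposition~\ref{Prop:Positivity}. The argument consists of completing squares, and all decimal numbers are exact. We first record three inequalities in one variable.

\begin{lemma}[Elementary inequalities] \label{Lem:Poly} \ \\
Let $w\in[0,1]$ and $z^2=1-w$, and put
\[
 \varphi=1.21z^2+\frac{1.58w+0.042}{1-2w/3},\qquad d_*=1+0.42z^2+1.1wz^2 .
\]
Then
\begin{enumerate}
 \item $\varphi\leq5$ and $wz^2\varphi\leq0.55$,
 \item $(0.825+1.2w)^2\leq(1+3.2w^3)\,d_*$,
 \item $1-wz^2(1+3.2w^3)-2.06w^2z^4-0.32w^4\geq\max\{0.38,\,0.55w^2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\varphi$ is convex, and less than $5$ at both endpoints. Moreover $(1-2w/3)\varphi\leq1.26-0.43w+0.81w^2$, and
\begin{multline*}
 0.55-0.367w-wz^2(1.26-0.43w+0.81w^2)\\
 =(0.9w^2-0.69w+0.05)^2+0.002w^3+(0.5475-1.558w+1.1239w^2).
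\end{multline*}
The last bracket has negative discriminant.

(2) The right-hand side minus the left-hand side equals
\[
 (w-0.6)^2(2.2216+3.3536w-2.048w^2-3.52w^3)+0.158624w-0.060401 .
\]
The cubic factor is concave and positive on $[0,1]$. For $w\geq0.39$ the linear remainder is positive. For $w\leq0.39$ the cubic factor exceeds $2.2$, so the first term exceeds $0.09$.

(3) The left-hand side equals
\[
 (w-0.75)^2(1.10375+1.15w-0.78w^2+3.2w^3)+0.379140625+0.00875w .
\]
The cubic factor is increasing, and the bound $0.38$ follows by treating $w\leq0.1$ and $w\geq0.1$ separately. This suffices for $w\leq0.82$. For $w\geq0.82$ the cubic factor exceeds $3.2$, and $0.38+3.2(w-0.75)^2-0.55w^2$ has negative discriminant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Positivity}]
Since $n\geq3$, the definitions in Section 3 give
\begin{gather*}
 \kappa\leq0.2,\qquad 2\kappa\leq\alpha\leq(2.5+3t)\kappa,\qquad g_0\geq1,\qquad 0\leq g_2\leq1+0.1z^2,\\
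 G_1\geq0.96t,\qquad G_2\geq z^2,\qquad0\leq\chi\leq3.2t,\qquad|\zeta|\leq2\kappa\sqrt t .
\end{gather*}
Write $V=V_1e_1+V_2e_2+z\xi$ with $\xi=\xi^\perp$. Then $\mu_k=rV_k$, and $|V|^2=|\mu|^2+z^2$ means that $V_1^2+V_2^2+|\xi|^2=1$. We introduce the vectors
\[
 X=2Jc^\perp,\qquad\Gamma=J(\hE e_1)^\perp,\qquad A=a'^\perp,\qquad B=z(\hE e_2)^\perp .
\]
Let $S$ be the restriction of the bilinear form $z\hE$ to the span of $e_3,\dots,e_{2n}$. We split $S=S_++S_-$, where $S_+$ commutes and $S_-$ anticommutes with $J$. Then
\begin{gather*}
 b^\perp=-rJ\Gamma,\qquad b'^\perp=\tfrac rzB,\qquad q^\perp=S\xi,\qquad q'^\perp=SJ\xi,\qquad\tr^\perp E=-z\tr S_+,\\
 \sum_{k\geq3}N(e_k)=|X|^2+|\Gamma|^2+|A|^2+|B|^2+|S|^2,\qquad 2[\Xi]=2z\ip\Gamma B+|S_+|^2-|S_-|^2 .
\end{gather*}

\emph{Step 1: The form $Q_\parallel$.}
Put $\hE_{jk}=\hE(e_j,e_k)$, $\rho=\sqrt{2w/3}$ and
\begin{align*}
 y_1&=2\sqrt{0.96t}\,c(e_1), & y_2&=z^2\hE_{22}, & y_3&=2z\,c(e_2),\\
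 y_4&=\sqrt{0.96t}\,z\hE_{12}, & y_5&=z\,a'(e_2), & y_6&=z\hE_{12}.
\end{align*}
Then
\begin{equation}\label{eq:plane}
\begin{aligned}
 G_1N(e_1)+G_2N(e_2)&\geq y_1^2+\dots+y_6^2+0.96tz^2|\Gamma|^2+z^2|B|^2,\\
 |\chi z^2(c\wedge b')(e_1,e_2)|&\leq2\rho\,(|y_1y_2|+|y_3y_4|).
\end{aligned}
\end{equation}
By \eqref{eq:relations} the last term of $Q_\parallel$ equals
\[
 r\,(\tr S_+)\big(z\hat\zeta y_1-\alpha zry_2+\alpha z^2y_5-2\kappa(1+\kappa)wV_2y_6+2\kappa wz\ip B{J\xi}\big),
\]
where $\hat\zeta=\zeta/(2\sqrt{0.96t})$ satisfies $\hat\zeta^2\leq\kappa^2/0.96$. We absorb this term using the squares $y_k^2$ and one half of $z^2|B|^2$. The cost is at most
\[
 \frac w4(\tr S_+)^2\left(\alpha^2z^4+z^2\,\frac{\alpha^2w+2\rho\alpha r|\hat\zeta|+\hat\zeta^2}{1-\rho^2}+8\kappa^2w^2\right).
\]
Now $(\tr S_+)^2\leq(2n-2)|S_+|^2$, $\alpha\leq5.5\kappa$ and $(2n-2)\kappa^2=\kappa(1-\kappa)$. We conclude that
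\begin{equation}\label{eq:Qpar}
 Q_\parallel\geq0.96tz^2|\Gamma|^2+\tfrac12z^2|B|^2-T|S_+|^2,
\end{equation}
where $T=T_0+2\kappa(1-\kappa)w^3$ and $T_0=\frac{25}4\kappa(1-\kappa)\,wz^2\varphi$.

\emph{Step 2: The form $Q_\perp$.}
Using $\vartheta=wq'-\mu_2b$ we expand
\begin{align*}
 Q_\perp={}&g_0\big(|X|^2+|\Gamma|^2+|A|^2+|B|^2+|S|^2\big)+\alpha wz^2|B|^2\\
 &+j\big(|S_+|^2-|S_-|^2\big)+l_1\ip{Jq^\perp}{A}+2\Pi,\\
 \Pi={}&\ip{A}{m_2X+m_4\Gamma-m_0B}+\ip{q'^\perp}{l_1X+l_2\Gamma-l_3B}\\
 &+\ip{B}{-m_1X+(m_3-im_6)\Gamma}-\ip{X}{(m_7-im_5)\Gamma}.
\end{align*}
The coefficients are
\begin{gather*}
 j=\alpha wz^2+2\kappa w(w+rV_1),\qquad l_1=2\kappa w^2,\qquad l_2=\kappa rw(w-\theta z^2),\qquad l_3=\kappa rwz,\\
 m_0=\tfrac12\alpha rz^3,\qquad m_1=\tfrac14rz\,(3g_2+5\alpha w-2\kappa w),\qquad m_2=\tfrac54\alpha wz^2,\\
 m_3=\tfrac12wz\big(\alpha((2+\theta)z^2-2w)+6\kappa w\big)+2\kappa rwz\,V_1,\\
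 m_4=\tfrac12r\big(\alpha z^2(4w-\theta z^2)+2\kappa w(3w-2+\kappa)\big)+\kappa(1+\kappa)w^2V_1,\\
 m_5=2\kappa(1+\kappa)w^2V_2,\qquad m_6=\kappa(1+\kappa)rwz\,V_2,\qquad m_7=\tfrac14\zeta rz^2 .
\end{gather*}
We have $|\xi|^2\leq1-V_1^2$ and $\frac12V_1^2\pm2\kappa wrV_1\geq-2\kappa^2w^3$. Hence
\begin{align*}
 1-j-\tfrac12|\xi|^2&\geq\tfrac12-1.1wz^2-0.48w^2>0,\\
 1+j-T-\tfrac12|\xi|^2&\geq\tfrac12+\alpha wz^2-T_0>0 .
\end{align*}
The last inequality follows from Lemma~\ref{Lem:Poly}(1). For $n\geq4$ we have $T_0\leq0.43$. For $n=3$ we have $T_0\leq0.55$ and $\alpha\geq\frac12$, so that $\alpha wz^2\geq T_0/10$.

Furthermore $|\xi|^2|S|^2\geq|q^\perp|^2+|q'^\perp|^2$ and $\frac12|q^\perp|^2+l_1\ip{Jq^\perp}A\geq-0.08|A|^2$. Together with \eqref{eq:Qpar} this gives
\begin{equation}\label{eq:reduced}
\begin{aligned}
 Q_\parallel+Q_\perp\geq{}&|X|^2+(1+0.96tz^2)|\Gamma|^2+(1+\tfrac12z^2+\alpha wz^2)|B|^2\\
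 &+0.92|A|^2+\tfrac12|q'^\perp|^2+2\Pi,
\end{aligned}
\end{equation}
with strict inequality if $S\neq0$.

It remains to show that the right-hand side of \eqref{eq:reduced} is positive definite in $X,\Gamma,B,A,q'^\perp$. For then $Q_\parallel+Q_\perp\geq0$, and equality forces these five vectors and $S$ to vanish. In that case \eqref{eq:plane}, $\rho<1$ and $t>0$ give $N(e_1)=N(e_2)=0$, and so $E=0$.

\emph{Step 3: Reduction to two variables.}
We complete the squares in $A$ and $q'^\perp$. The terms containing $B$ become $d\,|B|^2+2\ip{B}{-k_1X+k_2\Gamma}$, where
\begin{gather*}
 d=1+\tfrac12z^2+\alpha wz^2-\frac{m_0^2}{0.92}-2l_3^2,\\
 k_1=m_1-\frac{m_0m_2}{0.92}-2l_1l_3,\qquad k_2=m_3-im_6+\frac{m_0m_4}{0.92}+2l_2l_3 .
\end{gather*}
Since $0.33wz^4+0.08w^3\leq0.08$, we have $d\geq1+0.42z^2+\alpha wz^2$. Completing the square in $B$ leaves $F_1|X|^2-2\ip{X}{F_0\Gamma}+F_2|\Gamma|^2$, with
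\begin{align*}
 F_0&=\frac{m_2m_4}{0.92}+2l_1l_2+m_7-im_5-\frac{k_1k_2}d,\\
 F_1&=1-\frac{m_2^2}{0.92}-2l_1^2-\frac{k_1^2}d,\\
 F_2&=1+0.96tz^2-\frac{m_4^2}{0.92}-2l_2^2-\frac{|k_2|^2}d .
\end{align*}
We have to prove that $F_1>0$ and $F_2>|F_0|^2/F_1$.

We have $m_1\geq\alpha rwz$, while the two terms subtracted in $k_1$ add up to at most $\alpha rwz\,(0.75z^4+0.4w^2)$. Using also $2\kappa\geq\frac4{11}\alpha$, we get
\[
 0\leq k_1\leq m_1\leq\tfrac14rz\big(3.3-0.3w+\tfrac{51}{11}\alpha w\big).
\]
The quotient of the last expression by $1+0.42z^2+\alpha wz^2$ increases with $\alpha$, and $\alpha\leq1.1$. Thus
\[
 k_1\leq rz\,(0.825+1.2w),\qquad k_1/d\leq rz\,(0.825+1.2w)/d_* .
\]
By Lemma~\ref{Lem:Poly}(2) it follows that $k_1^2/d\leq wz^2(1+3.2w^3)$ and $(k_1/d)^2\leq wz^2(1+3.2w^3)/d_*$. The latter is at most $0.36$, because $z^2(0.604w-0.1512)+3.2w^4z^2\leq0.085+0.263$. With Lemma~\ref{Lem:Poly}(3) we arrive at
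\begin{equation}\label{eq:F1}
 0\leq k_1/d\leq0.6,\qquad F_1\geq\max\{0.38,\,0.55w^2\}.
\end{equation}

\emph{Step 4: The determinant.}
The numerical bounds in this step use that $w^k(1-w)^l$ is maximal at $w=k/(k+l)$. First,
\begin{gather*}
 m_0\leq0.55rz^3\leq0.18,\qquad m_2\leq1.375wz^2,\qquad m_6^2\leq0.007,\qquad|m_7|\leq0.039,\\
 2l_2^2\leq0.08w^3,\qquad-0.003\leq2l_1l_2\leq0.16w^4,\qquad-0.002\leq2l_2l_3\leq0.017,\\
 |\im F_0|\leq0.49w^2(1+z^2)|V_2|\leq0.49w|V_2|,
\end{gather*}
and $l_2\geq0$ for $w\geq0.5$.

The quantities $m_3$, $m_4$, $\re k_2$ and $\re F_0$ are affine in $V_1$. We mark their values at $V_1=0$ by a circle. The coefficient of $V_1$ lies in $[0,0.24w^2]$ for $m_4$ and in $[0,0.15]$ for $\re k_2$. By \eqref{eq:F1} it lies in $[-0.09,0.04]$ for $\re F_0$.

From $\alpha\leq(2.5+3t)\kappa$ we obtain
\[
 m_4^\circ\leq0.2rw(3.2-2w)+1.2rwz^2t\leq0.423 .
\]
From below, $m_4^\circ\geq-0.55r(1-4w)$ for $w\leq0.2$, and $m_4^\circ\geq\kappa r(4w-1-2w^2)$ for $w\geq0.2$. So $m_4^\circ\geq-0.11$ always, and $m_4^\circ\geq0$ for $w\geq0.3$. As $4wz^2+w^4\leq1.091$, it follows that
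\[
 -0.09\leq\frac{m_2m_4^\circ}{0.92}+2l_1l_2+m_7\leq0.64wz^2+0.16w^4+0.039\leq0.214 .
\]
For $m_3^\circ$ we use $2\kappa\leq\alpha\leq5.5\kappa$ and $0\leq\theta\leq1$:
\begin{align*}
 0&\leq m_3^\circ\leq\tfrac12wz(3.3-4.3w)\leq1.65\,w(1-w)^{1.8}\leq0.267&&\text{if }w\leq0.6,\\
 -0.105\leq-\tfrac12w^4z&\leq m_3^\circ\leq0.36wz\leq0.139&&\text{if }w\geq0.6 .
\end{align*}
The lower bound in the second line comes from $m_3^\circ\geq\frac12\kappa wz(11-16w)$ and $16w-11\leq5w^3$. For $w\geq0.6$ we also have $m_0\leq0.11$. With $s=|V_1|$ these estimates combine to the following table.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|c|c}
 & w\leq0.6 & w\geq0.6\\ \hline
 \text{range of }\re k_2^\circ & [-0.03,\,0.37] & [-0.105,\,0.21]\\
 \text{upper bound for }|\re k_2| & 0.52 & 0.21+0.15s\\
 \text{upper bound for }|m_4|-1.2rwz^2t & 0.28 & 0.25+0.24s\\
 \text{upper bound for }|\re F_0| & 0.41 & 0.28+0.09s\\
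 \text{upper bound for }(\im F_0)^2/F_1 & 0.17 & 0.44(1-s^2)\\
 \text{upper bound for }2l_2^2 & 0.02 & 0.08\\
 \text{lower bound for }d & 1.16 & 1
\end{array}
\]
If $|m_4|\leq\gamma+1.2rwz^2t$, then the Cauchy--Schwarz inequality and $9w^3z^2\leq0.96$ give
\[
 \frac{m_4^2}{0.92}\leq\frac{\gamma^2}{0.76}+\frac{(1.2rwz^2t)^2}{0.16}\leq\frac{\gamma^2}{0.76}+0.96tz^2 .
\]
For $w\leq0.6$ we therefore obtain
\[
 1-F_2+\frac{|F_0|^2}{F_1}\leq\frac{0.28^2}{0.76}+0.02+\frac{0.52^2+0.007}{1.16}+\frac{0.41^2}{0.38}+0.17<0.98 .
\]
For $w\geq0.6$ the same quantity is at most
\begin{multline*}
 \frac{(0.25+0.24s)^2}{0.76}+0.08+(0.21+0.15s)^2+0.007+\frac{(0.28+0.09s)^2}{0.38}+0.44(1-s^2)\\
 \leq0.86+0.36s-0.32s^2<0.97 .
\end{multline*}
In both cases $F_2>|F_0|^2/F_1$, which completes the proof.
\end{proof}

\end{document}
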